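\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
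\newcommand{\ad}{\mathrm{ad}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\nat}{\natural}
\newcommand{\git}{/\!\!/}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title[$E$-polynomials and mirror symmetry]{On the $E$-polynomial and mirror
symmetry of parabolic character varieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the $E$-polynomial of the character variety of a
punctured Riemann surface, for every connected reductive group and every
generic tuple of semisimple conjugacy classes. We then prove Betti topological
mirror symmetry for every Langlands dual pair of semisimple groups: generic
character varieties whose local monodromies have dual Levi subgroups as
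centralizers have the same stringy $E$-polynomial, twisted by natural gerbes.
The genus and the number of punctures are arbitrary, and no class is assumed to
be regular.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a compact Riemann surface of genus $g\ge0$ with $k\ge1$ marked points, and
a connected complex reductive group $G$ with maximal torus $T$ and Weyl group
$W$. Given $s=(s_1,\dots,s_k)\in T^k$, let $\cC_i$ be the conjugacy class of
$s_i$ and put
\[
\cU^s:=\Bigl\{(a_1,\dots,a_{2g},c_1,\dots,c_k)\in G^{2g}\times\prod_i\cC_i
\Bigm|\prod_{j=1}^g[a_{2j-1},a_{2j}]\prod_{i=1}^kc_i=1\Bigr\},
\]
where $[a,b]=aba^{-1}b^{-1}$. The \emph{parabolic character variety} is
$\cM^s:=\cU^s\git G$. The tuple $s$ is \emph{generic} if $\prod s_i\in[G,G]$
and
\[
\textstyle\prod_iw_i(s_i)\notin[M,M]\quad
\text{for all $w_i\in W$ and all proper Levi subgroups $M\supseteq T$.}
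\]

The computation of $E$-polynomials of such varieties by counting points began
with Hausel and Rodriguez-Villegas \cite{HRV}. It was continued in type $A$ by
Mereb \cite{Me} and by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}.
Camb\`o \cite{Ca} treated $\Sp_{2n}$ with one regular generic class, and we
write $E_n(q)$ for his polynomial. After related work in \cite{BK,KNP},
Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} treated every $G$ with
connected centre, provided that all the $s_i$ have centralizer $T$. They expect
polynomial count to hold without these two hypotheses. Recently Su \cite{Su}
proved the curious hard Lefschetz property and the $P=W$ conjecture for generic
character varieties of all reductive groups.

A second question is how these varieties behave under Langlands duality. Hausel
and Thaddeus \cite{HT} conjectured that the moduli spaces of $\SL_n$- and
$\mathrm{PGL}_n$-Higgs bundles have the same stringy $E$-polynomial. This was
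proved in \cite{GWZ} and refined in \cite{MS}. For parabolic Higgs bundles see
\cite{Sh} in type $A$ and \cite{WWW} in types $B$ and $C$. Character varieties
have a different mixed Hodge structure, and the analogous statement for them is
a separate conjecture \cite[Conjecture 3.3]{Ha}. De Amorin and Mereb \cite{dAM}
proved it for the groups isogenous to $\SL_n$, with one regular generic class.
They also explain how cases with a central class follow from \cite{MS} and
$P=W$. De Amorin \cite{dA} proposed a motivic version for all semisimple groups
and verified it for $\SL_2$.

In this paper we answer both questions in all types.

\begin{thmA}
Let $G$ be any connected reductive group, $z$ the dimension of its centre, and
$s$ any generic tuple. Then $\cM^s$ has polynomial count and
\[
E(\cM^s)=(q-1)^{2z}\sum_\tau H_\tau(q)^{2g-2+k}\,C_\tau(q).
\]
\end{thmA}

The sum is over the finite set of types of Definition \ref{def:type}. The
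functions $H_\tau$ and $C_\tau$ are given by \eqref{eq:H} and \eqref{eq:C}, and
they do not depend on $g$.

For the second result, let $G$ and $G^\nat$ be simply connected semisimple
groups with dual root systems. Their centres $Z$ and $Z^\nat$ are dual finite
groups, and for $K\le Z$ the Langlands dual of $G/K$ is $G^\nat/K^\perp$.
Following \cite{HT}, the character variety of $G/K$ is the orbifold
$\fM^s_{G/K}:=[\cU^s/(G_\ad\times K^{2g})]$, where $K^{2g}$ multiplies the
$a_j$. A \emph{mirror pair} consists of generic tuples $s$ in $G$ and $t$ in
$G^\nat$ such that, for each $i$, the centralizers $L_i$ of $s_i$ and
$L_i^\nat$ of $t_i$ are standard Levi subgroups with dual root systems. Each
tuple defines a gerbe, $B_t$ or $B_s$, on the other side
(\S\ref{ss:sectors}).

\begin{thmB}
For every mirror pair $(s,t)$ and every $K\le Z$,
\[
E_\st\bigl(\fM^s_{G/K},B_t\bigr)=E_\st\bigl(\fM^t_{G^\nat/K^\perp},B_s\bigr).
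\]
The gerbes can be omitted if some $L_i$ is a torus, or if $G$ has no factor of
type $A$.
\end{thmB}

We prove a finer statement, which exchanges twisted sectors and isotypic
components (Theorem \ref{thm:B}). For the varieties of \cite{Ca} we obtain the
following, with $E_0=1$.

\begin{cor*}
For $g\ge1$ and one regular generic class on each side,
\[
E_\st\bigl(\fM^t_{\SO_{2n+1}}\bigr)=E_\st\bigl(\fM^s_{\Sp_{2n}}\bigr)
=\frac12\sum_{m=0}^n\binom nm q^{2(2g-1)m(n-m)}E_m(q)E_{n-m}(q).
\]
\end{cor*}

Theorem A follows the strategy of \cite{HRV,Ca,GKNW}, namely the Frobenius
formula followed by M\"obius inversion, now applied to all Lusztig series. For
Theorem B we count all twisted sectors at once. The count is a sum over pairs
$(\gamma,\chi)$, where $\gamma$ is a semisimple element of a finite reductive
group and $\chi$ is a character of its centralizer. Outside type $A$,
genericity forces the contributing pairs to be modules over a Hecke algebra
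whose presentation is self-dual. In type $A$ the duality comes from Green's
classification. Our results concern $E$-polynomials; we do not compare the full
mixed Hodge polynomials.

Section \ref{s:prel} collects the results we quote, and Section \ref{s:geom}
describes the varieties and their twisted sectors. Theorem A is proved in
Section \ref{s:E}. Theorem B and its consequences are proved in Section
\ref{s:mirror}.

\section{Preliminaries}\label{s:prel}

\subsection{Mixed Hodge structures and Katz's theorem}

Let a finite abelian group $A$ act on a complex quasi-projective variety $Y$,
and let $\chi$ be a character of $A$. We write $E(Y)\in\Z[x,y]$ for the
$E$-polynomial of $H^*_c(Y)$, and $E(Y)_\chi$ for that of its $\chi$-isotypic
part. Inside $E$-polynomials, $q$ stands for $xy$. For an $A$-variety over
$\F_q$ with Frobenius $F$, put
\[
\#_\chi Y:=\frac1{|A|}\sum_{a\in A}\chi(a)\,
\bigl|\{y\in Y(\overline\F_q)\mid Fy=ay\}\bigr|.
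\]

\begin{thm}\label{thm:katz}
Let $Y,Y'$ be $A$-varieties spread out over a finitely generated ring
$R\subset\C$, and let $\phi$ run over all homomorphisms from $R$ to finite
fields $\F_q$.
\begin{enumerate}
\item \emph{(Katz, \cite[Appendix]{HRV})} If $|Y_\phi(\F_q)|=P(q)$ for all
$\phi$, with $P$ a fixed polynomial, then $E(Y)=P(xy)$.
\item \emph{(\cite[Theorem 2.15]{GWZ})} If $\#_\chi Y_\phi=\#_\chi Y'_\phi$ for
all $\phi$, then $E(Y)_\chi=E(Y')_\chi$.
\end{enumerate}
\end{thm}

Part (2) also applies when different groups $A$ and $A'$ act on $Y$ and $Y'$:
compare $Y\times A'$ with $A\times Y'$. Taking disjoint unions and products with
affine spaces, it applies to sums weighted by powers of $q$.

\begin{lem}\label{lem:lang}
If a connected algebraic group $\mathsf G$ acts on a variety over $\F_q$ with
finite stabilizers, every $F$-stable orbit has $|\mathsf G^F|$ rational points.
\end{lem}

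\begin{proof}
By Lang's theorem the orbit has a rational point, say with stabilizer $S$. The
rational points are $\{h\mid h^{-1}F(h)\in S\}/S$, and all fibres of the Lang
map have $|\mathsf G^F|$ elements.
\end{proof}

\subsection{Deligne--Lusztig characters and types}\label{ss:DL}

Let $X$ be the character lattice of $T$, and $\Phi\supset\Phi^+$ the roots and
the positive roots. For $\theta\in X\otimes\Q/\Z$, let $W_\theta$ be its
stabilizer and
$\Phi_\theta:=\{\alpha\in\Phi\mid\langle\theta,\alpha^\vee\rangle=0\}$. The
pairs $\pi(\theta):=(\Phi_\theta,W_\theta)$ form a finite set $\Pi$, ordered by
inclusion in both entries.

Let $\pi=(\Psi,W_\pi)\in\Pi$. Write $W_\Psi$ for the Weyl group of $\Psi$, put
$\Psi^+:=\Psi\cap\Phi^+$, and let $S_\pi$ be the subgroup
$\{\theta\mid\pi(\theta)\ge\pi\}$. Call $w\in W$ \emph{admissible} for $\pi$ if
it preserves $\Psi^+$ and normalizes $W_\pi$. In that case put
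\[
A_{\pi,w}:=\{a\in W_\pi\mid a\Psi^+=\Psi^+,\ aw=wa\}.
\]
Let $\mathrm{Uch}(\Psi,w)$ be the set of unipotent characters of a finite
reductive group with root system $\Psi^\vee$ and Frobenius twisted by $w$. For
$v\in W_\Psi w$, let $m_u(v)$ be the multiplicity of $u\in\mathrm{Uch}(\Psi,w)$
in the unipotent Deligne--Lusztig character of the torus of type $v$. The group
$A_{\pi,w}$ acts on $\mathrm{Uch}(\Psi,w)$, and $m_{au}(ava^{-1})=m_u(v)$. This
set, the action and the integers $m_u(v)$ are known explicitly and do not
depend on $q$ \cite[Chapter 4]{GM}.

\begin{defn}\label{def:type}
A \emph{type} is a triple $\tau=(\pi,w,u)$ with $\pi=(\Psi,W_\pi)\in\Pi$, with
$w$ admissible for $\pi$, and with $u\in\mathrm{Uch}(\Psi,w)$. Let $a_\tau$ be
the order of the stabilizer of $u$ in $A_{\pi,w}$. Taking determinants on $X$,
put
\begin{equation}\label{eq:H}
H_\tau(q):=a_\tau\,q^{|\Phi^+|}\,|W_\Psi|
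\Bigl(\sum_{v\in W_\Psi w}\frac{\det(vw^{-1})\,m_u(v)}{\det(q-v)}\Bigr)^{-1}.
\end{equation}
\end{defn}

Now let $G$ be split over $\F_q$, and fix an embedding
$\iota:\overline\F_q^\times\to\C^\times$. The maximal torus of type $v\in W$ has
group of rational points $\{h\in T\mid vF(h)=h\}$, of order $\det(q-v)$. Its
characters are indexed by the $\theta\in X\otimes\Q/\Z$ with $q\theta=v\theta$:
\begin{equation}\label{eq:thetav}
\theta_v(h):=\iota\bigl((q\xi-v\xi)(h)\bigr),\qquad
\xi\in X\otimes\Q\text{ a lift of }\theta.
\end{equation}
Let $R_v(\theta)$ be the corresponding Deligne--Lusztig character. The Jordan
decomposition of characters takes the following form.

\begin{thm}[{\cite[Proposition 5.1]{Lu}, \cite[\S2.6]{GM}}]\label{thm:lusztig}
The irreducible characters of $G^F$ are partitioned into series, indexed by the
$W$-orbits of pairs $(\theta,W_{\Phi_\theta}w)$ with $q\theta=w\theta$. Put
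$\pi=\pi(\theta)=(\Psi,W_\pi)$, and take $w$ to be the admissible element of
its coset. The series is a disjoint union of subsets indexed by the orbits
$A_{\pi,w}u$ in $\mathrm{Uch}(\Psi,w)$. For $\tau=(\pi,w,u)$ the subset has
$a_\tau$ elements, and each of them satisfies
\[
\frac{|G^F|}{\chi(1)}=H_\tau(q),\qquad
\langle\chi,R_v(\theta)\rangle=\det(w)\sum_{u'\in A_{\pi,w}u}m_{u'}(v)
\quad(v\in W_\Psi w).
\]
Moreover $\langle\chi,R_{v'}(\theta')\rangle=0$ unless $(v',\theta')$ is
$W$-conjugate to one of these pairs $(v,\theta)$.
\end{thm}

We also need the character values at a semisimple element $c\in G^F$ with
connected centralizer $C$. By \cite[Corollary 7.6]{DL},
\begin{equation}\label{eq:DL}
\chi(c)=\frac1{|C^F|_p}\sum_{T'\ni c}\ \sum_{\vartheta\in\mathrm{Irr}(T'^F)}
\epsilon_{T'}\epsilon_C\,\vartheta(c)\,
\langle\chi,R_{T'}^G(\vartheta)\rangle.
\end{equation}
Here $p$ is the characteristic, $T'$ runs over the $F$-stable maximal tori, and
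$\epsilon$ is $-1$ raised to the $\F_q$-rank.

\subsection{Characters of general linear groups}

\begin{thm}[Green \cite{Gr}, Zelevinsky {\cite[\S\S9--12]{Ze}}]\label{thm:green}
\leavevmode
\begin{enumerate}
\item The cuspidal characters of $\GL_r(\F_Q)$ correspond to the Galois orbits
$o$ of size $r$ of characters $\theta$ of $\F_{Q^r}^\times$. The central
character is the restriction of $\theta$.
\item The irreducible characters $\chi$ of $\GL_m(\F_Q)$ correspond to the
partition-valued functions $\Lambda$ on these orbits with
$\sum|o|\,|\Lambda(o)|=m$. This is compatible with field automorphisms and with
twisting by characters of the determinant. We have
\[
\frac{|\GL_m(\F_Q)|}{\chi(1)\,Q^{m^2/2}}=\prod_oh_{\Lambda(o)}(Q^{|o|}),
\]
where the function $h_\mu$ depends only on the partition $\mu$. The
multiplicities in a Harish-Chandra restriction are products over $o$ of
Littlewood--Richardson coefficients.
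\item Let $\psi$ be a nontrivial additive character of $\F_Q$. For each $\chi$
there is $I\subseteq\{1,\dots,m-1\}$ such that the character
$u\mapsto\psi(\sum_{i\in I}u_{i,i+1})$ of the upper unitriangular group occurs
exactly once in $\chi$.
\end{enumerate}
\end{thm}

\section{Parabolic character varieties}\label{s:geom}

\subsection{Geometry of character varieties}

Let $s$ be generic. Multiplying the $s_i$ by central elements with product $1$,
we assume from now on that all the $s_i$ lie in $T_1:=T\cap[G,G]$. The
following is well known; compare \cite[\S3]{GKNW}.

\begin{prop}\label{prop:geom}
The variety $\cU^s$ is smooth, and $G_\ad$ acts on it with finite stabilizers.
Hence $\cM^s$ is a geometric quotient.
\end{prop}

\begin{proof}
Suppose that all entries of a point of $\cU^s$ lie in a proper parabolic
subgroup $P$. We may assume that $P$ has a Levi subgroup $M\supseteq T$. Each
$c_i$ is $P$-conjugate to an element of $Ws_i$, so the image of the defining
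relation in $M/[M,M]$ contradicts genericity. Thus the entries generate an
irreducible subgroup, whose centralizer in $G_\ad$ is finite
\cite[Proposition 15]{Si}. The defining map takes values in $[G,G]$, and the
cokernel of its differential is dual to the Lie algebra of this centralizer. So
$\cU^s$ is smooth. All orbits have the same dimension, so they are closed.
\end{proof}

\subsection{Geometry of the twisted sectors}\label{ss:sectors}

In this subsection $(s,t)$ is a mirror pair for $G$ and $G^\nat$. Let $P^\vee$
be the coweight lattice of $G$. It is the cocharacter lattice of $T/Z$, and
also the character lattice of the maximal torus $T^\nat$ of $G^\nat$. The
pairing of $Z$ with $Z^\nat$ is $\langle\exp(2\pi i\mu),\nu\rangle=\mu(\nu)$
for $\mu\in P^\vee$. It is unchanged if we exchange $G$ and $G^\nat$.

For $\kappa\in Z^{2g}$ put
\[
\cI_\kappa:=\{(a,c,\gamma)\in\cU^s\times G_\ad\mid
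\gamma a_j\gamma^{-1}=\kappa_ja_j,\ \gamma c_i\gamma^{-1}=c_i
\text{ for all }i,j\}.
\]
The inertia stack of $\fM^s_{G/K}$ is
$\coprod_{\kappa\in K^{2g}}[\cI_\kappa/(G_\ad\times K^{2g})]$. The maps
$\cI_\kappa\to\cU^s$ are quasi-finite, so the elements $\gamma$ that occur have
bounded finite order. Put
\[
d(\gamma,c):=(2g-2)\dim\fg^\gamma+\sum_i\dim(\fg/\fg^{c_i})^\gamma,
\qquad d:=d(1,c).
\]
These numbers are even, and $d$ is the same for $s$ and for $t$.

\begin{lem}
The fermionic shift at $(a,c,\gamma)$ is $(d-d(\gamma,c))/2$.
\end{lem}

\begin{proof}
The tangent space of the orbifold is the middle cohomology of a complex
\[
\fg\longrightarrow\fg^{2g}\oplus\bigoplus_i\fg/\fg^{c_i}\longrightarrow\fg,
\]
which has no other cohomology by the proof of Proposition \ref{prop:geom}. The
automorphism acts on each term through $\mathrm{Ad}\,\gamma$, and each term is
self-dual by the Killing form. So the eigenvalues $\zeta$ and $\zeta^{-1}$ have
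equal multiplicities on the tangent space, and the shift is half the
codimension of the fixed subspace. That subspace has dimension $d(\gamma,c)$.
\end{proof}

We now define the gerbe $B_t$. Put $\bar L_i:=L_i/Z$, so that
$Z(L_i^\nat)=\mathrm{Hom}(\pi_1(\bar L_i),\C^\times)$. Choose an element
$t_i^\circ$ of finite order in the component of $Z(L_i^\nat)$ that contains
$t_i$. Its kernel defines a finite central covering $\tilde L_i\to\bar L_i$,
and $t_i^\circ$ becomes a character of the covering group $D_i$. As
$\cC_i=G_\ad/\bar L_i$, the orbifold carries an $\bar L_i$-torsor. The gerbe
$B_t$ is the product over $i$ of the gerbes of lifts of these torsors to
$\tilde L_i$, pushed forward by $t_i^\circ$. For $k=1$ and $L_1=G=\SL_n$ it is
the gerbe of \cite{HT}.

The local system that $B_t$ induces on the inertia stack is explicit. The pairs
$(c_i,\gamma)$ with $\gamma c_i\gamma^{-1}=c_i$ form the variety
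$G_\ad\times^{\bar L_i}\bar L_i$, where $\bar L_i$ acts on itself by
conjugation. It has the $D_i$-covering $G_\ad\times^{\bar L_i}\tilde L_i$.
Pulling these back, we get a covering $\tilde\cI_\kappa\to\cI_\kappa$ with
group $\prod D_i$. The local system is its isotypic part for
$t^\circ:=\boxtimes\,t_i^\circ$. (The opposite convention exchanges $x$ and $y$
on both sides of Theorem B.)

Let $\tilde\cI_\kappa^m$ be the part of $\tilde\cI_\kappa$ where the shift is
$m$. For $\nu\in(Z^\nat)^{2g}$, define a character of $Z^{2g}$ and a polynomial
by
\begin{align*}
\chi_\nu(\zeta)&:=\prod_{j=1}^g\langle\zeta_{2j-1},\nu_{2j}\rangle
\langle\zeta_{2j},\nu_{2j-1}\rangle^{-1},\\
E_{\kappa,\nu}(s,t)&:=\sum_mq^m\,
E\bigl(\tilde\cI_\kappa^m\git G_\ad\bigr)_{\chi_\nu\boxtimes t^\circ}.
\end{align*}
The characters of $Z^{2g}$ that are trivial on $K^{2g}$ are the $\chi_\nu$ with
$\nu\in(K^\perp)^{2g}$. The stringy $E$-polynomial is therefore
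\begin{equation}\label{eq:Est}
E_\st\bigl(\fM^s_{G/K},B_t\bigr)=\sum_{\kappa\in K^{2g}}\
\sum_{\nu\in(K^\perp)^{2g}}E_{\kappa,\nu}(s,t).
\end{equation}
The untwisted one is obtained by replacing every $t_i^\circ$ by $1$. Exchanging
the roles of the two groups defines $s_i^\circ$, $B_s$ and
$E^\nat_{\nu,\kappa}(t,s)$.

\subsection{Spreading out}\label{ss:spread}

Let $X_1$ be the character lattice of $T_1$, and let $\bar S_\pi$ be the image
of $S_\pi$ in $X_1\otimes\Q/\Z$. Choose an integer $N$ that kills all those
$\bar S_\pi$ which are finite. For a mirror pair, we also require $N$ to kill
$Z$, the $s_i^\circ$, the $t_i^\circ$, and every $\gamma$ that occurs in a
twisted sector on either side.

We spread everything out over a finitely generated ring $R\subset\C$ that
contains $1/N$ and the $N^2$-th roots of unity. We require $s_i$ to be an
$N$-th power in $T_1(R)$. For a mirror pair, we require $s_i/s_i^\circ$ and
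$t_i/t_i^\circ$ to be $N$-th powers in $Z(L_i)(R)$ and $Z(L_i^\nat)(R)$. After
localizing $R$, the following hold for every $\phi:R\to\F_q$.
\begin{itemize}
\item The tuples remain generic. Their entries have the same stabilizers in $W$
as before, and are killed by the same roots.
\item The stabilizers in $G_\ad$ are finite, and $\gamma^N=1$ on all twisted
sectors.
\item The geometric points of our quotients are the orbits \cite{Se}.
\end{itemize}
Note that $q\equiv1\pmod{N^2}$. We choose $\iota$ so that $\iota\circ\phi$ is
the identity on the $N$-th roots of unity, and we omit $\phi$ from the
notation.

\section{$E$-polynomial of $\cM^s$}\label{s:E}

\subsection{The $\F_q$-points of $\cM^s$}

We have $|G_\ad^F|=|G^F|/(q-1)^z$. So Lemma \ref{lem:lang} and the Frobenius
formula (see \cite[\S3]{HLRV}) give
\begin{equation}\label{eq:frob}
|\cM^s(\F_q)|=(q-1)^z\sum_\chi\Bigl(\frac{|G^F|}{\chi(1)}\Bigr)^{2g-2}
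\prod_i\omega_i(\chi),\qquad
\omega_i(\chi):=\sum_{c\in\cC_i^F}\frac{\chi(c)}{\chi(1)}.
\end{equation}
For $\sigma\in T$, let $\Phi^+_\sigma$ be the set of positive roots trivial on
$\sigma$. If $v\in W$ fixes $\sigma$, put
$\sgn_\sigma(v):=(-1)^{|\{\alpha\in\Phi_\sigma^+\mid v\alpha<0\}|}$. For a type
$\tau=(\pi,w,u)$ put
\[
P_i:=\{(\sigma,v)\in Ws_i\times W_\Psi w\mid v\sigma=\sigma\},\qquad
b_\tau(\sigma,v):=\frac{\det(w)\sgn_\sigma(v)\,m_u(v)}
{a_\tau|W_\Psi|\,q^{|\Phi_\sigma^+|}\det(q-v)}.
\]

\begin{lem}\label{lem:omega}
If $\chi$ is attached to $\theta$ and $\tau$ as in Theorem \ref{thm:lusztig},
then
\[
\omega_i(\chi)=H_\tau(q)\sum_{(\sigma,v)\in P_i}
b_\tau(\sigma,v)\,\theta_v(\sigma).
\]
\end{lem}

\begin{proof}
Sum \eqref{eq:DL} over $c\in\cC_i^F$. A sum over the $F$-stable maximal tori is
a sum over $v\in W$ with weights $|G^F|/(|W|\det(q-v))$. The rational points of
$\cC_i$ on the torus of type $v$ are the $\sigma\in Ws_i$ fixed by $v$, and at
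such a point $\epsilon_{T'}\epsilon_C=\sgn_\sigma(v)$. Hence
\[
\omega_i(\chi)=\frac{H_\tau(q)}{|W|}\sum_{(v,\theta')}\
\sum_{\substack{\sigma\in Ws_i\\v\sigma=\sigma}}
\frac{\sgn_\sigma(v)\,\langle\chi,R_v(\theta')\rangle\,\theta'_v(\sigma)}
{q^{|\Phi_\sigma^+|}\det(q-v)}.
\]
The inner sum depends only on the $W$-orbit of $(v,\theta')$. The stabilizer of
$(\theta,W_\Psi w)$ in $W$ is $W_\Psi\rtimes A_{\pi,w}$. By Theorem
\ref{thm:lusztig} we may therefore restrict to $\theta'=\theta$ and
$v\in W_\Psi w$, provided we multiply by $|W|/(|W_\Psi||A_{\pi,w}|)$. Now insert
the multiplicities. The group $A_{\pi,w}$ fixes $\theta$ and permutes $P_i$, so
the $|A_{\pi,w}|/a_\tau$ characters $u'$ contribute equally.
\end{proof}

\subsection{Calculation of $C_\tau$}

Fix $\pi$, an admissible $w$, and $(\sigma_i,v_i)\in P_i$ for $1\le i\le k$.
Let $\mu_w$ be the M\"obius function of the poset $\Pi^w$ of $w$-stable
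elements of $\Pi$. Define the complex number
\begin{equation}\label{eq:c}
c_{\pi,w}(\boldsymbol\sigma,\mathbf v):=
\sum_{\substack{\pi'\in\Pi^w,\ \pi'\ge\pi\\ \bar S_{\pi'}\text{ finite}}}
\mu_w(\pi,\pi')\sum_{\substack{\theta\in\bar S_{\pi'}\\w\theta=\theta}}\
\prod_{i=1}^k(\xi-v_i\xi)(\sigma_i),
\end{equation}
where $\xi\in X_1\otimes\Q$ is any lift of $\theta$. Each factor
$(\xi-v_i\xi)(\sigma_i)$ is an $N$-th root of unity, because $v_i$ fixes
$\sigma_i$.

\begin{lem}\label{lem:mob}
We have
\[
\sum_{\substack{\pi(\theta)=\pi\\q\theta=w\theta}}\ \prod_i\theta_{v_i}(\sigma_i)
=(q-1)^z\,c_{\pi,w}(\boldsymbol\sigma,\mathbf v).
\]
\end{lem}

\begin{proof}
If $q\theta=w\theta$, then $\theta$ has order prime to $q$, so
$\pi(\theta)\in\Pi^w$. By M\"obius inversion it is enough to compute, for each
$\pi'\ge\pi$ in $\Pi^w$, the sum of $\prod_i\theta_{v_i}(\sigma_i)$ over the
finite group $\Theta:=\{\theta\in S_{\pi'}\mid q\theta=w\theta\}$. The summand
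is a character of $\Theta$.

Suppose that $\bar S_{\pi'}$ is infinite. The lattice $X':=X^{W_{\pi'}}$ is
$w$-stable, and $X'\otimes\Q/\Z$ has finite index in $S_{\pi'}$. The pointwise
stabilizer of $X'$ in $W$ is the Weyl group of a Levi subgroup $M\supseteq T$,
and $X'$ is the character group of $M$. Since $\bar S_{\pi'}$ is infinite,
$M\ne G$. By genericity there is $\eta\in X'$ with $\eta(\prod\sigma_i)\ne1$.
Put $\xi:=(q-w)^{-1}\eta\in X'\otimes\Q$. Its class $\theta$ lies in $\Theta$,
and $v_i\xi=w\xi$ for all $i$. By \eqref{eq:thetav},
$\prod_i\theta_{v_i}(\sigma_i)=\iota(\eta(\prod\sigma_i))\ne1$. So the
character is nontrivial, and the sum vanishes.

Suppose that $\bar S_{\pi'}$ is finite. The kernel of
$S_{\pi'}\to\bar S_{\pi'}$ is $(\Q/\Z)^z$ with trivial action of $w$, and $q$
acts trivially on $\bar S_{\pi'}$. So $\Theta$ maps onto the $w$-fixed part of
$\bar S_{\pi'}$, with fibres of size $(q-1)^z$. As $\sigma_i\in T_1$, we may
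evaluate \eqref{eq:thetav} with $\xi\in\frac1NX_1$. Write
$q\xi-v_i\xi=(q-1)\xi+(\xi-v_i\xi)$. The first term is trivial on $\sigma_i$,
which is an $N$-th power in $T_1(\F_q)$. By the choice of $\iota$, the second
term gives the factor in \eqref{eq:c}.
\end{proof}

We can now define
\begin{equation}\label{eq:C}
C_\tau(q):=\frac{a_\tau^2\,|W_\Psi|}{|W|}
\sum_{(\boldsymbol\sigma,\mathbf v)\in P_1\times\dots\times P_k}
c_{\pi,w}(\boldsymbol\sigma,\mathbf v)\prod_{i=1}^kb_\tau(\sigma_i,v_i).
\end{equation}

\subsection{Main formula}

\begin{proof}[Proof of Theorem A]
We rewrite the sum over $\chi$ in \eqref{eq:frob} as a sum over all types
$\tau=(\pi,w,u)$ and all $\theta$ with $\pi(\theta)=\pi$ and $q\theta=w\theta$.
Each series then occurs $|W|/(|W_\Psi||A_{\pi,w}|)$ times. Each orbit
$A_{\pi,w}u$ has $|A_{\pi,w}|/a_\tau$ elements and accounts for $a_\tau$
characters. So the pair $(\tau,\theta)$ has weight $a_\tau^2|W_\Psi|/|W|$.
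Lemmas \ref{lem:omega} and \ref{lem:mob} now give
\[
|\cM^s(\F_q)|=(q-1)^{2z}\sum_\tau H_\tau(q)^{2g-2+k}C_\tau(q)
\]
for every $\phi:R\to\F_q$. The right side is a fixed rational function of $q$.
It takes integer values at infinitely many integers, so it is a polynomial.
Theorem \ref{thm:katz}(1) concludes the proof.
\end{proof}

\begin{example}\label{ex:reg}
Suppose that every $s_i$ has centralizer $T$. Then only $w=v_i=1$ contributes,
and
\[
C_\tau=\frac{[W:W_\Psi]^{k-1}\,a_\tau^{2-k}\,m_u(1)^k}{(q-1)^{k\dim T}}
\sum_{\substack{\pi'\ge\pi\\ \bar S_{\pi'}\text{ finite}}}
\mu_1(\pi,\pi')\,|\bar S_{\pi'}|.
\]
In particular $E(\cM^s)$ does not depend on $s$. For $\SL_2$ the poset $\Pi$ is
the chain $(\emptyset,1)<(\emptyset,W)<(\Phi,W)$, and the last sum equals $-2$,
$1$ and $1$ respectively. For $k=1$ we get
\[
E(\cM^s)=\frac{(q^3-q)^{2g-1}+(q^2-1)^{2g-1}+(2^{2g}-2)(q^2-q)^{2g-1}}{q-1},
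\]
which is the polynomial $E_1$ of \cite{Ca}.
\end{example}

\section{Mirror symmetry}\label{s:mirror}

Throughout this section $(s,t)$ is a mirror pair. We call $(L_1,\dots,L_k)$
\emph{coprime} if no $W$-orbit of roots meets the root systems of all the
$L_i$. This condition is the same for $(L_1^\nat,\dots,L_k^\nat)$.

\subsection{The $\F_q$-points of the twisted sectors}

Let $\varepsilon_r$ be the generator of $\F_{q^r}^\times$ with
$\iota(\varepsilon_r)=\exp(2\pi i/(q^r-1))$. For a split torus $S$ with dual
torus $S^\vee$, we identify $S^{\vee F}$ with the character group of $S^F$ by
the pairing
\[
(\mu(\varepsilon_1),\eta(\varepsilon_1))\longmapsto
\iota(\varepsilon_1)^{\langle\eta,\mu\rangle},\qquad
\mu\in X_*(S),\ \eta\in X^*(S).
\]
It is symmetric in $S$ and $S^\vee$. An element of $Z(L_i^\nat)^F$ gives a
character of $(T/Z)^F$ that is trivial on the coroots of $L_i$. It therefore
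extends uniquely to a character of $\bar L_i^F$ trivial on unipotent elements.
In the same way, elements of $Z^\nat$ are characters of $G_\ad^F$.

If $\delta\in\bar L_i^F$ has a lift $\tilde\delta\in\tilde L_i$, then
$t_i^\circ(\delta)$ is the value of $t_i^\circ$ on
$\tilde\delta^{-1}F(\tilde\delta)\in D_i$. Indeed, both expressions are
characters trivial on unipotent elements. For $\delta=\mu(\varepsilon_1)$ with
$\mu\in P^\vee$ we have
$\tilde\delta^{-1}F(\tilde\delta)=(N\mu)(\varepsilon_1^{(q-1)/N})$, and this is
the class of $\mu$ in $D_i$ by the choice of $\iota$. For the same reason,
$\nu(a)=\langle\tilde a^{-1}F(\tilde a),\nu\rangle$ for $\nu\in Z^\nat$ and
$a\in G_\ad^F$ with lift $\tilde a\in G$. Finally $t_i(\delta)=t_i^\circ(\delta)$
if $\delta^N=1$, because $t_i/t_i^\circ$ is an $N$-th power.

Put $\cN_{\kappa,\nu}:=\sum_mq^m\#_{\chi_\nu\boxtimes t^\circ}
(\tilde\cI_\kappa^m\git G_\ad)$. These remarks and Lemma \ref{lem:lang},
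applied to the twisted Frobenius maps, give
\begin{equation}\label{eq:N}
\cN_{\kappa,\nu}=\frac1{|G_\ad^F|}\sum_{(a,c,\gamma)}q^{\frac{d-d(\gamma,c)}2}
\prod_{j=1}^g\frac{\nu_{2j}(a_{2j-1})}{\nu_{2j-1}(a_{2j})}
\prod_{i=1}^kt_i(x_i^{-1}\gamma x_i).
\end{equation}
The sum is over the $a_j,\gamma\in G_\ad^F$ and
$c_i=x_is_ix_i^{-1}\in\cC_i^F$, with $x_i\in G^F$, that satisfy the equations
of $\cI_\kappa$. These equations do not depend on how the $a_j$ are lifted to
$G$. Note that \eqref{eq:N} does not involve the choice of $t_i^\circ$.

The expression \eqref{eq:N} is a product over the simple factors of $G$.
\emph{Until \S\ref{ss:end} we therefore assume that $G$ is almost simple.}

Choose a split reductive group $\bG$ with connected centre and derived group
$G$. We take $\GL_n$ if $G=\SL_n$, and $(G\times T)/Z$ otherwise. The dual
group $\bG^\vee$ has connected centre and derived group $G^\nat$. The two
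centres have the same dimension, which we now call $z$. Let $\bT$ and $\bL_i$
be the subgroups of $\bG$ that correspond to $T$ and $L_i$. By Steinberg's
theorem, the centralizer $H_\gamma$ of a semisimple element $\gamma$ of $\bG$
is connected. The same holds in $\bG^\vee$ and in Levi subgroups.

Let $\cD=\cD(\bG)$ be the crossed product of $\bG^F$ with the algebra of
functions on its set of semisimple elements. It is a direct factor of the
Drinfeld double of $\bG^F$. Its basis elements are written $1_\delta h$, and a
module is a representation $V=\bigoplus_\delta V_\delta$ of $\bG^F$ with
$hV_\delta=V_{h\delta h^{-1}}$. The algebra is semisimple. A simple module is
supported on the class of some $\gamma$, and is determined by the irreducible
representation $V_\gamma$ of $H_\gamma^F$. We attach four invariants to simple
modules.

\begin{enumerate}
\item[(a)] The number
$h_V:=|H_\gamma^F|\,q^{-\dim H_\gamma/2}/\dim V_\gamma$.
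\item[(b)] Let $\bL$ be a standard Levi subgroup, and $U_P$ the unipotent
radical of the corresponding standard parabolic subgroup. Let $V_\bL$ be the
$\cD(\bL)$-module whose fibre at $\delta\in\bL^F$ is the space of
$(U_P\cap H_\delta)^F$-invariants in $V_\delta$. This fibre is the
Harish-Chandra restriction of $V_\delta$ to $C_\bL(\delta)^F$.
\item[(c)] For a simple $\cD(\bL_i)$-module $V'$ supported on the class of
$\delta$, let $\beta_i(V')$ be the product of $t_i(\delta)$ and the scalar by
which $s_i$ acts on $V'$.
\item[(d)] For $\lambda=(\kappa,\nu)\in Z\times Z^\nat$, a
\emph{$\lambda$-symmetry} of $V$ is a linear automorphism $f$ with
$fV_\delta=V_{\kappa\delta}$ and $hf=\nu(h)fh$ for all $h\in\bG^F$. If $V$ has
a $\lambda$-symmetry $f$ and a $\lambda'$-symmetry $f'$, then $[f,f']$ is a
scalar by Schur's lemma, and we put
$\langle\lambda,\lambda'\rangle_V:=[f,f']^{-1}$. Otherwise we put
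$\langle\lambda,\lambda'\rangle_V:=0$.
\end{enumerate}

The next lemma is a variant of the Frobenius formula for cosets in
\cite[\S3]{dAM}.

\begin{lem}\label{lem:handle}
Let $V$ be a simple module with $V_\gamma\ne0$. Let $\lambda=(\kappa,\nu)$ and
$\lambda'=(\kappa',\nu')$, and put
$J_\kappa:=\{a\in\bG^F\mid\gamma a\gamma^{-1}=\kappa a\}$. Then
\[
\Omega:=\sum_{a\in J_\kappa,\ b\in J_{\kappa'}}\nu'(a)\nu(b)^{-1}[a,b]
\]
is central in $\C[H_\gamma^F]$, and it acts on $V_\gamma$ by
$\langle\lambda,\lambda'\rangle_V\,(|H_\gamma^F|/\dim V_\gamma)^2$.
\end{lem}

\begin{proof}
Write $H=H_\gamma^F$. The commutators lie in $H$. The sets $J_\kappa$ and
$J_{\kappa'}$ are empty or cosets of $H$, and they are stable under conjugation
by $H$. So $\Omega$ is central.

Suppose that $\Omega$ is nonzero on $V_\gamma$, and write $a=a_0h$ with
$h\in H$. Then for some $b$ and some $\delta\in Z\gamma$, the map
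\[
Y:=\sum_{h\in H}\nu'(h)\,hbh^{-1}:V_\delta\longrightarrow V_{\kappa'^{-1}\delta}
\]
is nonzero. It satisfies $hY=\nu'(h)^{-1}Yh$, and both fibres are irreducible
under $H$. So $Y$ is invertible, and $Y^{-1}$ extends to a $\lambda'$-symmetry
of the induced representation $V$. Writing $b=b_0h$ instead, we get a
$\lambda$-symmetry from $\sum_h\nu(h)^{-1}ha^{-1}h^{-1}$.

It remains to treat the case where symmetries $f$ and $f'$ exist. The operators
$I_a:=af$ and $I_b:=bf'$ preserve $V_\gamma$, and
\begin{equation}\label{eq:comm}
[I_a,I_b]=\nu'(a)\nu(b)^{-1}\,[f,f']\,[a,b].
\end{equation}
Put $n=\dim V_\gamma$. On $V_\gamma$, Schur orthogonality gives
$\sum_aI_aI_bI_a^{-1}=\frac{|H|}n\tr(I_b)$ and
$\sum_b\tr(I_b)I_b^{-1}=\frac{|H|}n$. Hence $\sum_{a,b}[I_a,I_b]=(|H|/n)^2$.
\end{proof}

\begin{prop}\label{prop:count}
Put $\lambda_j=(\kappa_j,\nu_j)$. Then
\[
\cN_{\kappa,\nu}=\frac{q^{d/2+(g-1)z}}{(q-1)^{2gz}}\sum_Vh_V^{2g-2+k}
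\prod_{j=1}^g\langle\lambda_{2j-1},\lambda_{2j}\rangle_V
\prod_{i=1}^k\sum_{V'}[V_{\bL_i}:V']\frac{\beta_i(V')}{h_{V'}},
\]
where $V$ and $V'$ run over the simple modules of $\cD(\bG)$ and $\cD(\bL_i)$.
\end{prop}

\begin{proof}
The map $\bG^F\to G_\ad^F$ is onto, with kernel of order $(q-1)^z$. Lift
$\gamma$ and the $a_j$ in \eqref{eq:N} to $\bG^F$. Since
$\dim H_\gamma=\dim\fg^\gamma+z$, we obtain the prefactor in the statement
times a sum over the semisimple classes $\gamma$ of $\bG^F$. The term of
$\gamma$ is $q^{-(g-1)\dim H_\gamma}/|H_\gamma^F|$ times the coefficient of $1$
in a product of central elements of $\C[H_\gamma^F]$. These are $g$ elements as
in Lemma \ref{lem:handle}, together with
\[
\Omega_i:=\sum_{c=xs_ix^{-1}\in\cC_i^F\cap H_\gamma}
q^{-\dim(H_\gamma/C_{H_\gamma}(c))/2}\;t_i(x^{-1}\gamma x)\;c
\qquad(1\le i\le k).
\]
The coefficient of $1$ in a central element is the sum of its eigenvalues on
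the irreducible representations $V_\gamma$, with weights
$(\dim V_\gamma)^2/|H_\gamma^F|$. So it suffices to show that $\Omega_i$ acts
on $V_\gamma$ by $h_V\sum_{V'}[V_{\bL_i}:V']\beta_i(V')/h_{V'}$.

Consider the commuting pairs formed by a conjugate of $\gamma$ and an element
of $\cC_i^F$. Summing over them in two ways shows that $\Omega_i$ acts by
\[
\frac{h_V}{|\bL_i^F|}\sum_{\delta\in\bL_i^F\text{ semisimple}}
q^{\dim C_{\bL_i}(\delta)/2}\,t_i(\delta)\tr(s_i,V_\delta).
\]
The element $s_i$ commutes with no nontrivial element of
$(U_P\cap H_\delta)^F$. So for every $u$ in this group, $s_iu$ is conjugate to
$s_i$ under it. Hence $\tr(s_i,V_\delta)=\tr(s_i,(V_{\bL_i})_\delta)$.
Decomposing $V_{\bL_i}$ into simple modules gives the claim.
\end{proof}

Call $V$ \emph{relevant} if $V_{\bL_i}\ne0$ for all $i$. Only relevant modules
contribute to the sum.

\begin{defn}
Suppose that for each of $\bG,\bG^\vee,\bL_i,\bL_i^\vee$ we are given a set of
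simple modules. Assume that the first two sets contain all relevant modules,
and that the restrictions (b) of their members have all their constituents in
the other sets. A \emph{matching} is a family of bijections $V\mapsto V^\nat$
between the sets attached to dual groups, such that
\begin{enumerate}
\item[(M1)] $h_V=h_{V^\nat}$ and $h_{V'}=h_{V'^\nat}$;
\item[(M2)] $[V_{\bL_i}:V']=[V^\nat_{\bL_i^\vee}:V'^\nat]$;
\item[(M3)] $\beta_i(V')=\beta_i(V'^\nat)$, with $s_i$ and $t_i$ exchanged on
the right;
\item[(M4)] $\langle(\kappa,\nu),(\kappa',\nu')\rangle_V=
\langle(\nu,\kappa),(\nu',\kappa')\rangle_{V^\nat}$.
\end{enumerate}
\end{defn}

By Proposition \ref{prop:count}, a matching implies
$\cN_{\kappa,\nu}=\cN^\nat_{\nu,\kappa}$ for all $\kappa\in Z^{2g}$ and
$\nu\in(Z^\nat)^{2g}$.

\subsection{A self-dual Hecke algebra}

\begin{lem}\label{lem:coprime}
If $G$ is not of type $A$, then $(L_1,\dots,L_k)$ is coprime.
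\end{lem}

\begin{proof}
Outside type $A$, the dominant short root is a fundamental weight $\varpi$. (In
simply laced types we regard all roots as short.) So $\varpi$ generates the
character group of a maximal Levi subgroup $M$ of $G$. If every $L_i$ had a
short root, there would be $w_i\in W$ with $\varpi(w_is_i)=1$ for all $i$. Then
$\prod w_i(s_i)\in[M,M]$, against the genericity of $s$. If every $L_i$ had a
long root, then every $L_i^\nat$ would have a short root, against the
genericity of $t$.
\end{proof}

Let $U$ be the unipotent radical of the standard Borel subgroup of $\bG$. For
$\delta\in\bT^F$ put $U_\delta:=(U\cap H_\delta)^F$. For
$x=(\delta,\theta)\in\bT^F\times\bT^{\vee F}$ define
\[
e_x:=\frac1{|\bT^F||U_\delta|}\sum_{h\in\bT^F,\ u\in U_\delta}
\theta(h)^{-1}1_\delta\,hu,\qquad e:=\sum_xe_x,\qquad\cH(\bG):=e\cD e.
\]
The $e_x$ are orthogonal idempotents. Call a simple module $V$ \emph{principal}
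if $eV\ne0$. Then $V\mapsto eV$ is a bijection from the principal modules to
the simple $\cH(\bG)$-modules. The same definitions apply to the $\bL_i$.

\begin{lem}\label{lem:principal}
If $V$ is principal, so are all constituents of $V_{\bL_i}$. If
$(L_1,\dots,L_k)$ is coprime, every relevant $V$ is principal.
\end{lem}

\begin{proof}
Let $V_\gamma\ne0$. Let $M\subseteq H_\gamma$ be the Levi subgroup in the
cuspidal support of $V_\gamma$, which is unique up to $H_\gamma^F$-conjugacy.
Split maximal tori are rationally conjugate, so $V$ is principal exactly when
$M$ is a split maximal torus of $\bG$. Harish-Chandra restriction preserves
cuspidal supports, and this gives the first claim.

Let $V$ be relevant, and let $A$ be the maximal split central torus of $M$. For
each $i$ there is $x_i\in\bG^F$ with $M\subseteq x_i\bL_ix_i^{-1}$. The split
torus $x_iZ(\bL_i)^0x_i^{-1}$ centralizes $M$, which has maximal rank, so it
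lies in $A$. Hence the split Levi subgroup $C_\bG(A)$ lies in
$x_i\bL_ix_i^{-1}$ for all $i$. By coprimality it has no roots. So it is a
split maximal torus, and it equals $M$.
\end{proof}

The next statement is a version of Yokonuma's presentation \cite{Yo}, in the
monodromic form used for endoscopy in \cite{LY}. The point here is that
$\delta$ and $\theta$ enter it symmetrically.

\begin{prop}\label{prop:hecke}
There are elements $T_\alpha\in\cH(\bG)$, indexed by the simple roots, which
satisfy the braid relations, the relations
$T_\alpha e_x=e_{r_\alpha x}T_\alpha$ for the simple reflections $r_\alpha$,
and
\[
T_\alpha^2e_x=\begin{cases}
e_x+(q^{1/2}-q^{-1/2})T_\alpha e_x&\text{if }\alpha(\delta)=\alpha^\vee(\theta)=1,\\
e_x&\text{otherwise,}\end{cases}
\]
for $x=(\delta,\theta)$. Let $T_w$ be the product of the $T_\alpha$ along a
reduced word for $w\in W$. Then the $T_we_x$ form a basis of $\cH(\bG)$.
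\end{prop}

\begin{proof}
Let $n_w\in G^F$ be the Tits representatives. Thus $n_wn_{w'}=n_{ww'}$ when the
lengths add, and $n_\alpha^2=\alpha^\vee(-1)$. If $\delta,\delta'\in\bT^F$ are
conjugate, the elements that carry $\delta$ to $\delta'$ form a coset
$n_wH_\delta^F$. The Bruhat decomposition of the connected group $H_\delta$
then shows that the $en_we_x$ form a basis of $\cH(\bG)$.

Suppose that the lengths of $w$ and $w'$ add. Every positive root $\alpha$ has
$w\alpha>0$ or $w'^{-1}\alpha>0$. Hence
\[
U_\delta=(U_\delta\cap n_w^{-1}Un_w)(U_\delta\cap n_{w'}Un_{w'}^{-1})
\]
for every $\delta$, and so $en_we\,n_{w'}e=en_{ww'}e$.

Let $\alpha$ be simple. If $\alpha(\delta)\ne1$, then
$n_\alpha U_\delta n_\alpha^{-1}=U_{r_\alpha\delta}$, and
$(en_\alpha e)^2e_x=\alpha^\vee(-1)e_x$. If $\alpha(\delta)=1$, then $U_\delta$
is the product of the root subgroup of $\alpha$ with a normal subgroup that is
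stable under $n_\alpha$. The usual computation in $\SL_2(\F_q)$ then gives
\[
q\,(en_\alpha e)^2e_x=\alpha^\vee(-1)e_x+
\sum_{a\in\F_q^\times}\alpha^\vee(a)\,en_\alpha e_x.
\]
The last sum is $(q-1)en_\alpha e_x$ if $\theta\circ\alpha^\vee$ is trivial,
that is, if $\alpha^\vee(\theta)=1$. Otherwise it is zero.

Choose a function $\varrho$ on the characters of $\F_q^\times$ with
$\varrho(1)=1$ and $\varrho(\eta)\varrho(\eta^{-1})=\eta(-1)$. Let
$q_\alpha(\delta)$ be $q^{1/2}$ if $\alpha(\delta)=1$, and $1$ otherwise. Put
\begin{equation}\label{eq:T}
T_\alpha:=\sum_{x=(\delta,\theta)}\varrho(\theta\circ\alpha^\vee)\,
q_\alpha(\delta)\;en_\alpha e_x.
\end{equation}
The quadratic relations follow from the two formulas above. The product along a
reduced word for $w$, applied to $e_x$, equals $en_we_x$ times
$\prod\varrho(\theta\circ\alpha^\vee)q_\alpha(\delta)$, where $\alpha$ runs
over the positive roots with $w\alpha<0$. This scalar is nonzero and does not
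depend on the word. The braid relations and the basis property follow.
\end{proof}

\begin{prop}\label{prop:matchcop}
If $(L_1,\dots,L_k)$ is coprime, there is a matching of the principal modules.
\end{prop}

\begin{proof}
By Lemma \ref{lem:principal}, the principal modules form sets of the required
kind. The relations of Proposition \ref{prop:hecke} determine the
multiplication in the basis $T_we_x$. So
$T_we_{(\delta,\theta)}\mapsto T_we_{(\theta,\delta)}$ is an isomorphism
$\cH(\bG)\cong\cH(\bG^\vee)$. In the same way
$\cH(\bL_i)\cong\cH(\bL_i^\vee)$. These isomorphisms define the bijections.

(M1) The trace $\mathsf t:=\sum_Vh_V^{-1}\tr(\,\cdot\,,V)$ on $\cD$ takes the
value $q^{\dim H_\delta/2}$ on $1_\delta$, and vanishes on $1_\delta h$ for
$h\ne1$. Therefore $\mathsf t(T_we_x)=0$ for $w\ne1$, and
\[
\mathsf t(e_x)=\frac{q^{\dim H_\delta/2}}{|\bT^F||U_\delta|}
=(q^{1/2}-q^{-1/2})^{-\dim\bT}.
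\]
So the isomorphism preserves $\mathsf t$. The irreducible characters of
$\cH(\bG)$ are linearly independent, so $h_V=h_{V^\nat}$. The same argument
applies to $\bL_i$.

(M2) The $\cH(\bL_i)$-module attached to $V_{\bL_i}$ has underlying space $eV$.
By \eqref{eq:T}, the generators $e_x$ and $T_\alpha$ of $\cH(\bL_i)$ act on it
as the elements of $\cH(\bG)$ with the same names. So restriction commutes with
the isomorphisms.

(M3) The scalar $\beta_i(V')$ is the eigenvalue of
$\sum_{(\delta,\theta)}t_i(\delta)\theta(s_i)e_{(\delta,\theta)}$ on the
$\cH(\bL_i)$-module attached to $V'$. This element is carried to its
counterpart for $\bL_i^\vee$.

(M4) Let $\lambda=(\kappa,\nu)$ act on $\cD$ by $1_\delta\mapsto1_{\kappa\delta}$
and $h\mapsto\nu(h)^{-1}h$. A $\lambda$-symmetry is an operator that implements
this automorphism on $V$. The automorphism sends $e_{(\delta,\theta)}$ to
$e_{(\kappa\delta,\nu\theta)}$, so it fixes $e$. Hence it is implemented on $V$
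if and only if it is implemented on $eV$, and commutators of symmetries can be
computed on $eV$. It also fixes every $T_\alpha$, because $\alpha(\kappa)=1$
and $\nu$ is trivial on $G^F$. So the isomorphism carries the action of
$(\kappa,\nu)$ to that of $(\nu,\kappa)$.
\end{proof}

\subsection{Groups of type $A$}

\begin{prop}\label{prop:matchA}
If $\bG=\bG^\vee=\GL_n$, there is a matching of all simple modules.
\end{prop}

\begin{proof}
A semisimple $\gamma$ identifies $\F_q^n$ with $\bigoplus_P\F_P^{m_P}$. Here
$P$ runs over monic irreducible polynomials, $\F_P:=\F_q[\mathsf X]/(P)$, and
$\gamma$ is multiplication by $\mathsf X$. Thus
$H_\gamma^F=\prod_P\GL_{m_P}(\F_P)$.

Identify $\F_{q^r}^\times$ with its character group by the symmetric pairing
$(\varepsilon_r^i,\varepsilon_r^j)_r:=\iota(\varepsilon_r)^{ij}$. For
$c\in\F_q^\times$ it satisfies $(c,b)_r=(c,\Nm b)_1$. The Galois group acts on
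pairs formed by an element and a character of $\F_{q^r}^\times$ through
$(a,b)\mapsto(a^q,b^{1/q})$. Let $\mathcal O$ be the union over $r$ of the sets
of orbits of size $r$. An element of $\mathcal O$ amounts to a polynomial $P$,
the minimal polynomial of $a$, together with a cuspidal character of
$\GL_{r/\deg P}(\F_P)$.

By Theorem \ref{thm:green}, the simple $\cD$-modules correspond to the
partition-valued functions $\Lambda$ on $\mathcal O$ with
$\sum|o|\,|\Lambda(o)|=n$. In these terms:
\begin{itemize}
\item $h_V=\prod_oh_{\Lambda(o)}(q^{|o|})$;
\item the multiplicities in $V_\bL$ are products over $o$ of
Littlewood--Richardson coefficients;
\item $\det\gamma=\prod_o(\Nm a)^{|\Lambda(o)|}$, and the centre acts through
the character $\prod_o(\Nm b)^{|\Lambda(o)|}$, where $(a,b)$ represents $o$;
\item $V$ has a $(\kappa,\nu)$-symmetry if and only if $\Lambda$ is invariant
under $(a,b)\mapsto(\kappa a,\nu b)$.
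\end{itemize}
The involution $(a,b)\mapsto(b,a)$ permutes $\mathcal O$ and preserves the
sizes of orbits. We use it to define $V\mapsto V^\nat$, for $\GL_n$ and for
each block of $\bL_i$. The first three items give (M1), (M2) and (M3). By the
fourth, (M4) follows once we show that any two symmetries of $V$ commute.

Let $f$ be a $(\kappa,\nu)$-symmetry and $f'$ a $(\kappa',\nu')$-symmetry. Let
$\zeta$ generate the cyclic group $\langle\kappa,\kappa'\rangle$. Since
$\zeta\gamma$ is conjugate to $\gamma$, the substitution
$\mathsf X\mapsto\zeta\mathsf X$, applied coordinatewise, defines
$\sigma\in\GL_n(\F_q)$ with $\sigma\gamma\sigma^{-1}=\zeta\gamma$ and
$\sigma^n=1$. So there are powers $a\in J_\kappa$ and $b\in J_{\kappa'}$ of
$\sigma$. As $q\equiv1\pmod{n^2}$, the determinant of $\sigma$ is an $n$-th
power, and $\nu(\sigma)=\nu'(\sigma)=1$. By \eqref{eq:comm},
$[f,f']=[I_a,I_b]$.

Write $V_\gamma=\boxtimes_P\chi_P$. On each $\F_P$ use the additive character
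obtained from a fixed one on $\F_q$ by the trace. For each $P$ take the
lexicographically first subset $I$ that Theorem \ref{thm:green}(3) provides for
$\chi_P$. This gives a character $\psi$ of the product of the upper
unitriangular groups, whose eigenspace in $V_\gamma$ is a line.

The elements $a$ and $b$ permute the factors $\GL_{m_P}(\F_P)$ through field
isomorphisms. Because $I_a$ and $I_b$ exist, they permute the $\chi_P$ up to
twists by characters of the determinant. Neither operation changes the chosen
subsets, so $a$ and $b$ fix $\psi$. Hence $I_a$ and $I_b$ preserve the line,
and the scalar $[I_a,I_b]$ is $1$.
\end{proof}

\subsection{Main theorem and consequences}\label{ss:end}

We return to an arbitrary simply connected semisimple group $G$.

\begin{thm}\label{thm:B}
For every mirror pair $(s,t)$, every $\kappa\in Z^{2g}$ and every
$\nu\in(Z^\nat)^{2g}$,
\[
E_{\kappa,\nu}(s,t)=E^\nat_{\nu,\kappa}(t,s).
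\]
If $(L_1,\dots,L_k)$ is coprime, neither side changes when all the $t_i^\circ$
and $s_i^\circ$ are replaced by $1$.
\end{thm}

\begin{proof}
Every simple factor has a matching. In type $A$ this is Proposition
\ref{prop:matchA}. In the other types it is Lemma \ref{lem:coprime} together
with Proposition \ref{prop:matchcop}. By Proposition \ref{prop:count} and the
multiplicativity of \eqref{eq:N}, we get
$\cN_{\kappa,\nu}=\cN^\nat_{\nu,\kappa}$ for every $\phi:R\to\F_q$. Theorem
\ref{thm:katz}(2) gives the first claim.

For the second claim it suffices, by the same theorem and by symmetry, to show
that every factor $t_i^\circ(x_i^{-1}\gamma x_i)$ in \eqref{eq:N} equals $1$.
We may assume that $G$ is almost simple. Lift $\gamma$ to $\bG^F$, and let $V$
be the simple module for which $V_\gamma$ is the trivial representation. This
module is relevant. By Lemma \ref{lem:principal} all constituents of
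$V_{\bL_i}$ are principal, so $x_i^{-1}\gamma x_i$ is $\bar L_i^F$-conjugate to
an element of $(T/Z)^F$. That element has order dividing $N$, so it is an
$N$-th power, because $q\equiv1\pmod{N^2}$. Hence $t_i^\circ$ is trivial on it.
\end{proof}

\begin{proof}[Proof of Theorem B]
Sum Theorem \ref{thm:B} over $\kappa\in K^{2g}$ and $\nu\in(K^\perp)^{2g}$, and
use \eqref{eq:Est}. The tuple $(L_1,\dots,L_k)$ is clearly coprime if some
$L_i$ is a torus. If $G$ has no factor of type $A$, it is coprime by Lemma
\ref{lem:coprime}.
\end{proof}

In genus zero, the next statement says that the generic Deligne--Simpson
problem has the same answer for dual groups.

\begin{cor}
Let $(s,t)$ be a mirror pair with $(L_1,\dots,L_k)$ coprime. Then $\cU^s$ is
nonempty if and only if $\cU^t$ is nonempty.
\end{cor}

\begin{proof}
The $E$-polynomial of a nonempty variety has positive leading coefficient. So
an untwisted stringy $E$-polynomial vanishes exactly when the orbifold is
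empty.
\end{proof}

\begin{proof}[Proof of the Corollary in the Introduction]
Take $G=\Sp_{2n}$ and $K=1$, so that $G^\nat=\mathrm{Spin}_{2n+1}$ and
$G^\nat/K^\perp=\SO_{2n+1}$. The first equality is Theorem B.

For the second, normalize $c_1=s_1$. An element of $G$ that fixes a point of
$\cU^s$ then lies in $T$. Its eigenvalues are $\pm1$, since otherwise its
centralizer would lie in a proper Levi subgroup. So the sectors are indexed by
$\{\pm1\}^n$ modulo $\pm1$. As in \cite[\S3.2]{Ca}, the fixed locus of an
element with $m$ signs $-1$ is a product of the representation varieties for
$\Sp_{2m}$ and $\Sp_{2n-2m}$, with regular generic classes. By Example
\ref{ex:reg}, its quotient by $T$ has $E$-polynomial $E_mE_{n-m}$.

The dimension in rank $n$ is $(2g-1)n(2n+1)-n$. The shift is half the
codimension, namely $2(2g-1)m(n-m)$. Summing over $\{\pm1\}^n$ counts every
sector twice, which gives the formula.
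\end{proof}

\end{document}
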